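\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}_\infty}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\by}{\boldsymbol{y}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\trdeg}{trdeg}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}

\title{Algebraic independence of the zeros of Goss $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at positive integer exponents, the zeros of the abelian Goss $L$-functions of any global function field are simple, and that they satisfy no algebraic relations except those coming from Frobenius and rescaling. This follows from an inequality of Schanuel type for the values of these functions and their derivatives at arbitrary points. One consequence concerns the irreducible polynomials $P$ of $\FF_2[T]$: although $\sum_P \frac{1}{P-1}$ is $0$, the part of this sum coming from $P$ of odd degree is transcendental.
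\end{abstract}

\maketitle

\section{Introduction}

Sums over the primes of a function field are tied to the zeros of Goss's $L$-functions, and this paper is about the arithmetic of those zeros. Here is the smallest case. Let $P$ run over the irreducible polynomials of $\FF_2[T]$, and put
\[ L(x)=\prod_P \Big(1-\frac{x^{\deg P}}{P}\Big)^{-1}=1+\frac{x}{T^2+T}+\frac{x^2}{(T^2+T)(T^4+T)}+\cdots . \]
This function is entire, with one zero $\rho_n\in\FF_2((T^{-1}))$ of degree $2^n$ for each $n\geq 1$. Its logarithmic derivative at $x=1$ gives
\[ \sum_{\deg P \text{ odd}} \frac{1}{P-1}=\sum_{n\geq 1}\frac{1}{\rho_n-1}. \]
Thakur conjectured \cite{Th1}, and Speyer proved \cite{Sp}, that the odd and even degrees cancel, so that the sum of $1/(P-1)$ over all $P$ is $0$. We will show that the displayed sum is transcendental, and that $\rho_1,\rho_2,\ldots$ are algebraically independent over $\FF_2(T)$.

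For the general results, let $\cX$ be a smooth projective geometrically connected curve over $\FF_q$, of characteristic $p$, with function field $K$. Fix a closed point $\infty$, of any degree $\delta$, and let $A$ be the ring of functions regular away from $\infty$. Let $\CC$ be the completion of an algebraic closure of $K_\infty$, and let $\Kb\subset\CC$ be the algebraic closure of $K$. The letter $P$ denotes a closed point of $\cX$, and $I$ a nonzero ideal of $A$.

A \emph{Hecke character of weight $k\geq1$} is a homomorphism $\psi$ to $\Kb^\times$ from the divisors of $\cX$ prime to an effective divisor $\ff$, such that
\[ \psi(\dv a)=a^{-k}\qquad\text{whenever } a\in K^\times,\ a\equiv 1 \bmod \ff . \]
We take $\ff$ minimal (it may contain $\infty$) and put $\psi(P)=0$ for $P\mid\ff$. We also require the normalization that $a^k\psi(aA)$ is a root of unity whenever the ideal $aA$ is prime to $\ff$. It implies that $\psi(\infty)$ is $0$ or a root of unity. The characters $I\mapsto\chi(I)I^{-k}$ of Goss \cite[Chapter 8]{Go1}, with $\chi$ a primitive ray class character of finite order, are of this form. Define
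\[ L(\psi,x)=\prod_{P\neq\infty}\big(1-\psi(P)x^{\deg P}\big)^{-1}=\sum_{n\geq0}S_nx^n,\qquad S_n=\sum_{\deg I=n}\psi(I). \]
This is an entire function on $\CC$ with infinitely many zeros (Corollary~\ref{entire}). All of them satisfy $|x|>1$, since $|S_n|<1$ for $n>0$.

There are two obvious sources of relations. If $\psi'=\psi\cdot c^{\deg}$ for a constant $c$, then $L(\psi',x)=L(\psi,cx)$, and we call $\psi$ and $\psi'$ \emph{equivalent}. If $p\mid k$, then $\psi^{1/p}$ is a Hecke character, and the zeros of $L(\psi,x)$ are the $p$-th powers of those of $L(\psi^{1/p},x)$, with the same multiplicities. So we fix a set $\cH$ containing one character from each equivalence class of weight prime to $p$.

\begin{theorem}\label{zeros}
Every zero of every $L(\psi,x)$ is simple. Distinct members of $\cH$ have no zero in common, and the set of all zeros of all the $L(\psi,x)$ with $\psi\in\cH$ is algebraically independent over $K$.
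\end{theorem}

We deduce this from a statement about values. Write $\partial^jL=\sum_n\binom{n}{j}S_nx^{n-j}$ for the $j$-th hyperderivative. Call a triple $(\psi,x,j)$ \emph{Eulerian} if $x$ is a root, of multiplicity greater than $j$, of the missing Euler factor $1-\psi(\infty)x^\delta$. For example, let $A=\FF_q[T]$ and $\psi_k(P)=P^{-k}$ for monic $P$. The only Eulerian triples for these characters are the $(\psi_k,1,0)$ with $q-1\mid k$. They give the values $\zeta(k)$ which Carlitz expressed through powers of the period of the Carlitz module.

\begin{theorem}\label{main}
Let $(\psi_i,x_i,j_i)$, for $1\leq i\leq m$, be distinct triples in $\cH\times\CC^\times\times\ZZ_{\geq0}$. Suppose that none is Eulerian, except possibly for one, which has $j_i=0$. Then
\[ \trdeg_K K\big(x_1,\ldots,x_m,\ \partial^{j_1}L(\psi_1,x_1),\ldots,\partial^{j_m}L(\psi_m,x_m)\big)\geq m . \]
\end{theorem}

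The $x_i$ are not assumed to be algebraic, and this is what allows us to reach the zeros.

\begin{proof}[Proof of Theorem~\ref{zeros}]
Take distinct pairs $(\psi_i,\rho_i)$ with $\psi_i\in\cH$ and $L(\psi_i,\rho_i)=0$. As $|\rho_i|>1$, the triples $(\psi_i,\rho_i,0)$ are not Eulerian. So $\rho_1,\ldots,\rho_m$ are algebraically independent, and in particular distinct. If $\rho$ were a multiple zero, the triples $(\psi,\rho,0)$ and $(\psi,\rho,1)$ would give $\trdeg_KK(\rho)\geq2$. Simplicity for $\psi\notin\cH$ follows from the two relations above.
\end{proof}

In characteristic $2$, Speyer showed that $\sum_P 1/(P^k-1)$ is rational when $q-1\mid k$. Weighting the primes by their degrees changes the answer completely.

\begin{cor}\label{primes}
Let $P$ run over the monic irreducible polynomials of $\FF_q[T]$. The sums
\[ \sum_P\frac{\deg P}{P^k-1},\qquad k\geq1,\ p\nmid k, \]
are algebraically independent over the field generated by $K$ and all the Carlitz zeta values $\zeta(1),\zeta(2),\ldots$.
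\end{cor}

\begin{proof}
The $k$-th sum is $\partial L(\psi_k,1)/\zeta(k)$. Consider the numbers $\partial L(\psi_k,1)$ for $p\nmid k$, the $\zeta(k)$ for $p\nmid k$ and $q-1\nmid k$, and $\zeta(q-1)$. By Theorem~\ref{main} they are algebraically independent. The other zeta values lie in the field generated by those just listed, because $\zeta(pk)=\zeta(k)^p$ and $\zeta(l(q-1))\in K\zeta(q-1)^l$ by \cite{Ca}.
\end{proof}

Theorem~\ref{zeros} also spreads to generic $p$-adic exponents. Define the $1$-unit $\langle I\rangle$ as in \cite[\S8.2]{Go1}, using a uniformizer at $\infty$ which lies in $K$, and put $L(\chi,x,y)=\sum_I\chi(I)\langle I\rangle^{-y}x^{\deg I}$ for $y\in\ZZ_p$. Let $\chi$ run over pairwise inequivalent primitive ray class characters of finite order.

\begin{cor}
There is a dense $G_\delta$ subset of $\ZZ_p$, containing the positive integers, such that for each $y$ in it the zeros of all the $L(\chi,x,y)$ are simple, distinct and algebraically independent over $K$.
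\end{cor}

\begin{proof}
Fix finitely many $\chi$, a closed disc $|x|\leq q^n$, and a nonzero polynomial $B\in K[Y_1,\ldots,Y_m]$. For each $y$, list with multiplicity the zeros of these $L(\chi,x,y)$ in the disc. Consider the set of $y$ for which $B$ vanishes at some $m$ entries of the list, taken from different positions. The functions vary continuously with $y$, uniformly on the disc \cite[\S8.9]{Go1}, so their zeros do too, and this set is closed. It contains no positive integer $k$, by Theorem~\ref{zeros}, since $L(\chi,x,k)$ is an $L(\psi,x)$ with $x$ rescaled by an algebraic constant. So it is nowhere dense. Remove all of these countably many sets. The choice $B=Y_1-Y_2$ gives simplicity and distinctness.
\end{proof}

We do not prove the same for any specified $y\notin\ZZ$, and we prove nothing about the absolute values of the zeros.

\subsection{History of the problem}
Classically one expects the zeros of Dirichlet $L$-functions to be simple, not to be shared, and to have linearly independent positive ordinates. Goss proposed analogues of the Riemann hypothesis and of the simplicity conjecture in characteristic $p$ \cite{Go2}. The known results on simplicity come from Newton polygons. Wan \cite{Wan}, Diaz-Vargas, Poonen and Sheats \cite{Sh} treated the zeta function of $\FF_q[T]$, and B\"ockle \cite{Bo} treated a supersingular elliptic curve. Kramer-Miller and Upton \cite{KU} found the Newton polygons for the zeta functions of all ordinary curves, which gives the simplicity of almost all zeros when $\delta=1$. These results cover every $y\in\ZZ_p$. At positive integers, Theorem~\ref{zeros} covers every zero, every curve, every $\infty$ and every abelian character. We know of no earlier result on algebraic independence of zeros.

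Work on transcendence has concentrated on $x=1$. There Yu \cite{Yu} proved that the Carlitz zeta values are transcendental, and Chang and Yu \cite{CY} found all their algebraic relations. See \cite{LP,GN,Ye} for results on characters, elliptic curves and Artin twists.

Several ideas below come from elsewhere. The function $\Phi$ of Section~\ref{trace} is a relative of Drinfeld's shtuka function \cite{Th2}. Formulas like Proposition~\ref{ratio} are due to Carlitz \cite{Ca}, Anderson and Thakur \cite{AT} and Demeslay \cite{Dem} for $\FF_q[T]$, and to Thakur \cite{Th2} and Green and Papanikolas \cite{GP} in cases of higher genus. Section~\ref{tails} adapts an argument of Kubota's type \cite{Ku} to characteristic $p$. The use of Mahler's method for Carlitz logarithms is due to Denis \cite{Den}. Nishioka's theorem \cite{Ni}, proved in characteristic $p$ by Fernandes \cite{Fe}, requires algebraic coefficients. Section~\ref{mahler} removes that requirement for our series, using a count of valuations in place of Philippon's criterion \cite{Ph}. The passage to a first nonvanishing derivative in Step 3 there is a device going back to Chudnovsky.

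\section{The trace formula, and sums over ideals of one degree}\label{trace}

Let $F=\Kb(\cX)$ be the function field of $\cX_{\Kb}$. A \emph{point} is an element of $\cX(\Kb)$, and it is \emph{constant} if it lies in $\cX(\overline{\FF}_q)$. Elements $a\in K$ are also functions on $\cX$, and $\xi$ is the point with $a(\xi)=a$. Let $\sigma$ be the $\Kb$-linear $q$-Frobenius morphism of $\cX_{\Kb}$. We write $y^{(n)}=\sigma^n(y)$, so that $a(y^{(1)})=a(y)^q$ for $a\in K$ and $\sigma^*[y]=q[y^{(-1)}]$. For $h\in F$ put
\[ \sigma h=h\circ\sigma,\qquad h_{[n]}=h\cdot\sigma h\cdots\sigma^{n-1}h. \]
A closed point $P$ is identified with the sum of the constant points over it, and functions are evaluated on divisors multiplicatively. Thus $h(P)=h_{[\deg P]}(y)$ for any $y$ over $P$. Also $(\sigma h/h)(P)=1$ for almost all $P$ when $h\neq 0$.

Fix a Hecke character $\psi$ of weight $k$, and an integer $e$ with $q^e\geq k$.

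\begin{lem}\label{Phi}
There is $\Phi\in F^\times$ with $\Phi(P)=\psi(P)$ for every $P$, and with
\[ \dv\Phi=\sum_{P\mid\ff}n_P[y_P]+(q^e-k)[\xi]-[\xi^{(e)}]+\sigma^*W-W . \]
Here $y_P$ lies over $P$, we have $0<n_P<q^{\deg P}-1$, and the divisor $W$ contains no constant point.
\end{lem}

\begin{proof}
The map $a\mapsto a^k\psi(\dv a)$ is a character of $(\mathcal{O}_{\cX}/\ff)^\times$. As $\Kb^\times$ has no $p$-torsion and $\ff$ is minimal, this character is $\prod a(y_P)^{n_P}$, with $n_P$ in the stated range. Let $Z$ be the displayed divisor without $\sigma^*W-W$. Then $\psi(\dv a)=a(Z)$, and taking $a\in\FF_q^\times$ shows that $q-1\mid\deg Z$. Now $\sigma^*-1$ multiplies degrees by $q-1$, and on $\Pic^0$ it is dual to the Lang isogeny, hence surjective. So $Z+\sigma^*W-W=\dv\Phi$ for some $W$ and $\Phi$.

We can move $W$ off the constant points. Indeed, its class is the difference of the classes of fibres of two maps to $\mathbb{P}^1$. Each map sends the constant points into $\mathbb{P}^1(E)$, for a finite extension $E$ of $K\overline{\FF}_q$, and $E\neq\Kb$. Such a move multiplies $\Phi$ by a function $\sigma h/h$.

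Since $a(\sigma^*W)=a(W)$, Weil reciprocity gives $\Phi(\dv a)=\psi(\dv a)$. So $\eta=\psi/\Phi$ is a character of $\Pic(\cX)$. After scaling $\Phi$, we may assume that $\eta$ kills a class of degree $1$. By class field theory, $\eta$ then corresponds to a geometrically connected cyclic \'etale cover of degree prime to $p$. Take a nonzero function $g$ on this cover, over $\Kb$, on which the Galois group acts through $\eta$. Then $\sigma g/g$ lies in $F$, has a divisor of the form $\sigma^*W'-W'$, and takes the value $\eta(P)$ at almost all $P$. Multiply $\Phi$ by it, and move $W$ once more. The new $\eta$ is trivial at almost all $P$, so it is trivial. For $P\mid\ff$, both $\Phi(P)$ and $\psi(P)$ are $0$.
\end{proof}

We use the trace formula of Anderson and B\"ockle--Pink \cite{An}, \cite[Chapter 9]{BP} in the following form. If $\mathcal{F}$ is a line bundle on $\cX_{\Kb}$ with $H^0(\mathcal F)=0$, and $\tau:\sigma^*\mathcal F\to\mathcal F$ is a homomorphism, then
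\begin{equation}\label{tf}
\prod_P\det\big(1-x\tau\mid \mathcal{F}|_P\big)^{-1}=\det\big(1-x\tau\mid H^1(\mathcal F)\big).
\end{equation}

\begin{prop}\label{ratio}
For every sufficiently large $s$ there is $H\in F^\times$ such that, with $\Psi=\Phi\cdot\sigma H/H$ and $y_n=\xi^{(n-s)}$, we have
\[ S_n\neq0,\qquad S_{n+1}/S_n=\Psi(y_n)\qquad\text{for all large } n . \]
\end{prop}

\begin{proof}
Fix a nonconstant $t\in A$ and a large integer $l$. For $N\geq e$ put
\[ D_N=l\infty-W+\sum_{n=e+1}^N[\xi^{(n)}],\qquad M_N=H^0(\Omega^1(D_N)). \]
Put $c_N=t(\xi^{(N)})^{-1}$ and $\Phi_N=\Phi\cdot(1-c_Nt)$. For $N>e$, the divisor $\dv\Phi_N+\sigma^*D_N-D_N$ is effective, because $1-c_Nt$ vanishes at $\xi^{(N)}$, and it contains $\infty$. So $h\mapsto\Phi_N\,\sigma h$ defines a map $\tau$ on $\mathcal{O}(-D_N)$. Its Euler factor is $1$ at $\infty$, and is $(1-\Phi_N(P)x^{\deg P})^{-1}$ elsewhere.

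Let $\mathcal C$ be the $\Kb$-linear Cartier operator, for which $\Res_{y^{(1)}}(h\,\mathcal C\omega)=\Res_y(\sigma h\cdot\omega)$. Put $\kappa\omega=\mathcal C(\Phi\omega)$ and $\kappa_N\omega=\mathcal C(\Phi_N\omega)$. By Serre duality, $\kappa_N$ on $M_N$ is the transpose of $\tau$ on $H^1$. Since $c_N\to0$ in $\CC$, formula \eqref{tf} gives, coefficient by coefficient,
\[ L(\psi,x)=\lim_{N\to\infty}\det(1-x\kappa_N\mid M_N). \]

Both $\kappa$ and $\omega\mapsto\kappa(t\omega)$ send $M_n$ into $M_{n+1}$. Extend scalars to $F$, and let $y\in\cX(F)$ be the generic point. By Riemann--Roch there is a section $\omega_y$ of $\Omega^1(D_e+[y])$ with residue $1$ at $y$. Let $\omega_{y^{(1)}}$ be obtained by applying $\sigma$ to its coefficients. Comparing residues shows that
\[ u=\kappa\omega_y-\Phi(y)\omega_{y^{(1)}}\qquad\text{and}\qquad u'=\kappa(t\omega_y)-(t\Phi)(y)\omega_{y^{(1)}} \]
lie in $M_{e+1}\otimes F$. These relations specialize at all but finitely many points $y$. So there is $n_0>e+1$ such that the specializations $\omega_n$ at $\xi^{(n)}$, for $n\geq n_0$, satisfy $M_n=M_{n-1}\oplus\Kb\omega_n$ and
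\[ \kappa_N\omega_n=\phi_n\omega_{n+1}+u_n,\qquad \phi_n=\Phi_N(\xi^{(n)}),\quad u_n=(u-c_Nu')(\xi^{(n)}). \]
Note that $\phi_N=0$.

Extend a basis of $M_{n_0-1}$ by $\omega_{n_0},\ldots,\omega_N$, and consider the matrix of $1-x\kappa_N$. To the column of $\omega_{n_0}$ add $x^{n-n_0}\phi_{n_0}\cdots\phi_{n-1}$ times the column of $\omega_n$, for each $n>n_0$. That column becomes
\[ \omega_{n_0}-\sum_{n=n_0}^Nx^{n-n_0+1}\phi_{n_0}\cdots\phi_{n-1}u_n\in M_{n_0}[x]. \]
The matrix is now block triangular. One diagonal block is unitriangular, and the other has the fixed size $\dim M_{n_0}$. Expand the latter along its last column and let $N\to\infty$. We obtain
\[ L(\psi,x)=\lambda\Big(\omega_{n_0}-\sum_{n\geq n_0}x^{n-n_0+1}h_n\,u(\xi^{(n)})\Big),\qquad h_n=\prod_{i=n_0}^{n-1}\Phi(\xi^{(i)}), \]
where $\lambda$ is a linear form on $M_{n_0}$ with coefficients in $\Kb[x]$. For large $s$ and $d$, the coefficient of $x^d$ involves only $n$ in a range of fixed length above $d-s$. It therefore has the form $S_d=h_{d-s}H(\xi^{(d-s)})$, for a fixed $H\in F$.

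Finally, every large $d$ is the degree of some $P\nmid\ff\infty$. At a place of $\Kb$ over $P$, the term $\psi(P)$ is the only non-integral term of $S_d$. So $S_d\neq0$ and $H\neq0$.
\end{proof}

\begin{lem}\label{local}
Let $r\in F^\times$ and $\Xi=\Psi\cdot\sigma r/r$. Let $y$ lie over a closed point $P$ of degree $f$. If $\Xi_{[f]}$ has neither a zero nor a pole at $y$, then $\Xi_{[f]}(y)=\psi(P)$.
\end{lem}

\begin{proof}
We have $\Xi_{[f]}=\Phi_{[f]}\cdot\sigma^f(Hr)/(Hr)$, whose order at $y$ is
\[ \ord_y\Phi_{[f]}+(q^f-1)\ord_y(Hr). \]
If $P\mid\ff$, the first term is $q^in_P$ for some $i$, which is not divisible by $q^f-1$. So $P\nmid\ff$ and both terms vanish. Hence $\Xi_{[f]}(y)=\Phi(P)$.
\end{proof}

Let $w$ be a place of $\Kb$ over $P$. As $n\to\infty$ in a residue class modulo $\deg P$, the points $y_n$ converge $w$-adically to a constant point over $P$, and every such point arises from some class. The convergence is doubly exponential, since $a(y_n)=a^{q^{n-s}}$ for a uniformizer $a\in K$ at $P$.

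\begin{cor}\label{entire}
The function $\Psi_{[\delta]}$ vanishes at every point over $\infty$. The series $L(\psi,x)$ is entire and has infinitely many zeros.
\end{cor}

\begin{proof}
In each residue class modulo $\delta$, the ratio $S_{n+\delta}/S_n=\Psi_{[\delta]}(y_n)$ tends to $0$, to $\infty$, or to a root of unity $\psi(\infty)$. Only the first is compatible with $S_n\to0$. So $L$ is entire, and it is not a polynomial.
\end{proof}

\begin{cor}\label{dichotomy}
Let $r\in F$ and $x\in\Kb^\times$, and put $u_n=x^nS_nr(y_n)$. Let $w$ be a place of $\Kb$ over $P$, and let $f=\deg P$. As $n\to\infty$ through multiples of $f$,
\[ |u_{n+f}-\psi(P)x^fu_n|_w\quad\text{tends to $0$ or to $\infty$.} \]
\end{cor}

\begin{proof}
We may assume $r\neq0$. Then $u_{n+f}/u_n=x^f\Xi_{[f]}(y_n)$, and $y_n$ tends to a point $y$. If $\Xi_{[f]}$ vanishes at $y$, the limit is $0$. If it has a pole, the limit is $\infty$. Otherwise $u_n$ grows at most exponentially, while $u_{n+f}/u_n-\psi(P)x^f$ is doubly exponentially small by Lemma~\ref{local}. Then the limit is $0$.
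\end{proof}

\section{Telescoping}

A zero of $L(\psi,x)$ could be algebraic for a simple reason: the series $\sum x^nS_n$ might telescope. We now show that telescoping happens only at Eulerian triples.

Fix finitely many characters in $\cH$ and a positive multiple $Q$ of $\delta$. Apply Proposition~\ref{ratio} to all of them with the same $s$, divisible by $Q$, and put $\varphi=\sigma^Q$. A \emph{block} is a pair $(\psi,X)$ with $X\in\Kb^\times$, and its \emph{multiplier} is $\mu=X\Psi_{[Q]}$.

\begin{lem}\label{mult}
Let $(\psi,X)$ and $(\psi',X')$ be blocks, of weights $k$ and $k'$. Suppose that $\mu^n/\mu'^{\,n'}=\varphi r/r$, with $n,n'\geq0$ and $r\in F^\times$. Then $kn=k'n'$. If $n$ and $n'$ are powers of $p$, then $n=n'$ and the blocks are equal.
\end{lem}

\begin{proof}
Let $y$ lie over a closed point $P$ whose degree $f$ is divisible by $Q$. Multiply the values of both sides at $y,y^{(Q)},\ldots,y^{(f-Q)}$. For almost all such $P$, we get
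\[ X^{nf/Q}\psi(P)^n=X'^{\,n'f/Q}\psi'(P)^{n'}. \]
By Chebotarev's theorem, every ray class modulo $\ff+\ff'$ whose degree is a large multiple of $Q$ contains two of these closed points. Their difference is $\dv a$, with $a$ nonconstant and $a\equiv1$. So $a^{-kn}=a^{-k'n'}$, and $kn=k'n'$.

If $n$ and $n'$ are powers of $p$, then $n=n'$ and $k=k'$, because the weights are prime to $p$. The display now shows that the ray class character $\psi/\psi'$ is trivial in degree $0$. So $\psi$ and $\psi'$ are equivalent, hence equal. Then $X=X'$, by taking two consecutive values of $f/Q$.
\end{proof}

In the block $(\psi,X)$, we extend each vector $\gamma=(\gamma_0,\ldots,\gamma_{Q-1})\in\Kb^Q$ to a sequence by the rule $\gamma_{d+Q}=X\gamma_d$. We say that $\gamma$ \emph{telescopes} if
\[ \beta_\gamma:=\sum_{d=0}^{Q-1}\gamma_d\Psi_{[d]}\quad\text{equals}\quad R-\mu\,\varphi R\quad\text{for some } R\in F . \]
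Such an $R$ is unique, by Lemma~\ref{mult} with $n'=0$. Equivalently, there are unique $R_d\in F$, with $R_0=R$, such that
\[ R_{d+Q}=XR_d,\qquad \gamma_d=R_d-\Psi\,\sigma R_{d+1}\qquad(d\in\ZZ). \]
So the telescoping sequences form a vector space stable under shifts. For large $n$, the numbers $G_n=S_nR_n(y_n)$ satisfy
\begin{equation}\label{tel}
G_n-G_{n+1}=\gamma_nS_n .
\end{equation}
If $\gamma_d=x^d$, then uniqueness gives $R_d=x^dR$. Write $\Sigma_n=\sum_{d<n}x^dS_d$.

\begin{lem}\label{noconst}
If $\gamma_d=x^d$ telescopes, then $\Sigma_n=-x^nS_nR(y_n)$ for all large $n$.
\end{lem}

\begin{proof}
By \eqref{tel}, $\Sigma_n+G_n$ equals a constant $c\in\Kb$ for all $n\geq j$, where $j$ is large and fixed. Let $w$ be a place of $\Kb$ over a closed point $P$ of very large degree $f$. Put $\lambda=\psi(P)x^f$, so that $|\lambda|_w>1$. The ideals of degree at most $f+j$ which are divisible by $P$ are the $PI$ with $\deg I\leq j$, and these $I$ are prime to $P$. Hence, modulo $w$,
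\[ \Sigma_{f+j}/\lambda\equiv\Sigma_j,\qquad x^{f+j}S_{f+j}/\lambda\equiv x^jS_j . \]
Also $y_{f+j}\equiv y_j$, so $R(y_{f+j})\equiv R(y_j)$. Therefore $c\equiv c/\lambda\equiv0$. This holds for all $P$ of large degree, so $c=0$.
\end{proof}

\begin{prop}\label{euler}
If $\gamma$ telescopes, then $\gamma_d=\psi(\infty)\gamma_{d+\delta}$ for all $d$.
\end{prop}

\begin{proof}
Suppose not. The sequences $\gamma_d-\psi(\infty)\gamma_{d+\delta}$, for telescoping $\gamma$, then form a nonzero space stable under shifts. It contains an eigenvector, so
\[ x^d=\gamma_d-\psi(\infty)\gamma_{d+\delta} \]
for some telescoping $\gamma$ and some $x$ with $x^Q=X$. In particular $x^d$ telescopes. We show that $x$ violates the product formula.

Let $w$ lie over $P\neq\infty$, put $f=\deg P$, and suppose that $|x|_w<1$. Then
\[ \Sigma_{n+f}-\psi(P)x^f\Sigma_n=\sum_{P\nmid I,\ \deg I<n+f}\psi(I)x^{\deg I} \]
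has absolute value $1$ at $w$. This contradicts Lemma~\ref{noconst} and Corollary~\ref{dichotomy}.

Now let $w$ lie over $\infty$, and suppose that $|x|_w\leq1$. Then $|\Sigma_n|_w=1$ and $\gamma_nS_n\to0$. Let $R_d$ and $G_n$ be attached to $\gamma$, and put $u_n=x^nS_nR_\delta(y_n)$. The functions attached to the sequence $x^d$ are $R_d-\psi(\infty)R_{d+\delta}$. So for large $n$ divisible by $Q$, Lemma~\ref{noconst} gives $-\Sigma_n=G_n-\psi(\infty)u_n$. Moreover $G_{n+\delta}=x^{-\delta}u_{n+\delta}$, and $G_n-G_{n+\delta}\to0$ by \eqref{tel}. Hence
\[ -x^\delta\Sigma_n=u_{n+\delta}-\psi(\infty)x^\delta u_n+o(1), \]
which again contradicts Corollary~\ref{dichotomy}.

Thus $|x|_w\geq1$ at every place, with strict inequality over $\infty$. This is impossible.
\end{proof}

\section{Independence of the tails}\label{tails}

Let $z\in K$ be a uniformizer at $\infty$, regarded as a function on $\cX$. Put $\pi=z(\xi)$ and $b=q^Q$. Expansion at the constant point to which $\xi$ reduces embeds $F$ in $\Kb((z))$, and $\varphi$ becomes the substitution $z\mapsto z^b$. For large $n$, evaluation at $y_{s+Qn}$ is the substitution $z=\pi^{b^n}$.

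For a vector $\gamma$ in a block $(\psi,X)$, define
\[ U_\gamma=\sum_{d\geq0}\gamma_d\Psi_{[d]}=\sum_{l\geq0}X^l\,\Psi_{[Ql]}\,\varphi^l\beta_\gamma\in\Kb((z)). \]
By Corollary~\ref{entire}, this converges formally and also on a small punctured disc. It satisfies $U_\gamma=\beta_\gamma+\mu\,\varphi U_\gamma$. For large $n$ divisible by $Q$,
\begin{equation}\label{tail}
\sum_{d\geq n}\gamma_dS_d=X^{n/Q}S_nU_\gamma(y_n).
\end{equation}
The definition and \eqref{tail} also make sense for $X\in\CC^\times$.

\begin{prop}\label{func}
Take finitely many distinct blocks, and a linearly independent family of vectors in each. Suppose that no nonzero linear combination within a family telescopes, except possibly the multiples of one member $\gamma_d=x^d$ of one family, where $x$ is a root of unity. Then the series $U_\gamma$ are algebraically independent over $F$.
\end{prop}

\begin{proof}
If the exceptional member telescopes, put $U_0=U_\gamma-R$. Then $U_0\neq0$. Indeed $x^nS_nU_\gamma(y_n)\to0$ by \eqref{tail}, while $|x^nS_nR(y_n)|=|\Sigma_n|=1$ by Lemma~\ref{noconst}. Call the remaining series $U_1,U_2,\ldots$. We have $U_i=\beta_i+\mu_i\varphi U_i$, with $\beta_0=0$.

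Extend $\varphi$ to $F[Y_0,Y_1,\ldots]$ by $\varphi Y_i=(Y_i-\beta_i)/\mu_i$, omitting $Y_0$ if there is no $U_0$. Call $B$ \emph{semi-invariant} if $\varphi B\in F\cdot B$. The ideal of relations among the $U_i$ is stable under $\varphi$. Suppose it is nonzero. Since $\varphi$ preserves leading monomials, a relation with least leading monomial is semi-invariant. Write it as $\sum B_nY_0^n$; each $B_n$ is then semi-invariant. If all $B_n$ lie in $F$, two of them are nonzero, since $U_0\neq0$. This makes a positive power of $\mu_0$ equal to some $\varphi r/r$, contrary to Lemma~\ref{mult}.

So there is a nonconstant semi-invariant $B\in F[Y_1,Y_2,\ldots]$, and we take one of least degree. For a hyperderivative $\partial^\nu$ in the $Y_i$, we have $\varphi\partial^\nu B=\prod\mu_i^{\nu_i}\cdot\partial^\nu\varphi B$. So $\partial^\nu B$ is semi-invariant, and it is constant when $\nu\neq0$. By Taylor's formula, $B-B(0)$ is additive:
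\[ B=\sum c_{i,n}Y_i^n-c,\qquad\text{with each $n$ a power of $p$.} \]
The quantity $\mu_i^{-n}\varphi c_{i,n}/c_{i,n}$ is the same for all nonzero terms. By Lemma~\ref{mult}, only one exponent $n$ and only one block occur. The ratios of the $c_{i,n}$ are then fixed by $\varphi$, so they lie in $\Kb$. After scaling, $B=(\sum e_iY_i)^n-c$ with $e_i\in\Kb$ not all zero.

Put $\beta=\sum e_i\beta_i$, and let $\mu$ be the multiplier of the block. Semi-invariance says that $c=\beta^n+\mu^n\varphi c$. If $n>1$, then $dc=0$, so $c$ is a $p$-th power in $F$. Then $B$ is the $p$-th power of a semi-invariant of smaller degree, which is impossible. So $n=1$, and the combination of vectors with coefficients $e_i$ telescopes. This is a contradiction.
\end{proof}

\section{Mahler's method with transcendental parameters}\label{mahler}

Keep $z$, $\pi$ and $b$ as in Section~\ref{tails}. We have $F=\Kb(\bw)$, where $\bw$ is a finite tuple of series in $\FF_b[[z]]$ which contains $z$ and is algebraic over $\FF_b(z)$. Note that $\bw(z^b)=\bw(z)^b$.

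\begin{theorem}\label{crit}
Let $\alpha_1,\ldots,\alpha_m\in F^\times$ vanish at $z=0$, and put
\[ g_i(X_i,z)=\sum_{n\geq0}X_i^n\,\alpha_i(z)\alpha_i(z^b)\cdots\alpha_i(z^{b^{n-1}}). \]
Let $x\in(\CC^\times)^m$. Let $\cU$ be the set of $X\in(\Kb^\times)^m$ such that $X_i=X_j$ exactly when $x_i=x_j$, and $X_i=1$ exactly when $x_i=1$. Suppose that the $g_i(X_i,z)$ are algebraically independent over $F$ for every $X\in\cU$. Then, for all large $n$, the $x_i$ and the $g_i(x_i,\pi^{b^n})$ generate a field of transcendence degree at least $m$ over $K$.
\end{theorem}

The proof compares two estimates for the dimension of a space of polynomials.

\begin{lem}\label{count}
Let $E$ be a field. Let $\bu$ and $\by$ be finite tuples in an extension of $E$, with $\trdeg_EE(\bu)=1$ and $\trdeg_{E(\bu)}E(\bu,\by)=r$. Let $V(h,e)$ be the $E$-span of the monomials of degree at most $h$ in $\bu$ and at most $e$ in $\by$.
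\begin{enumerate}
\item We have $\dim V(h,e)\ll he^r$ for $h\geq e\geq1$.
\item Let $v$ be a valuation, trivial on $E$, with $v(\varpi)=1$ for some member $\varpi$ of $\bu$. Let $J\geq1$, and let $\theta_0,\ldots,\theta_J\in V(h,e)$ be nonzero, with $v(\theta_l)=c+\lambda b^l$ for a constant $c$ and an integer $1\leq\lambda\leq h$. Then $\dim V(bJh,bJe)\geq\lambda b^J$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a transcendence basis $\by'\subset\by$ over $E(\bu)$, and a basis of $E(\bu,\by)$ over $E(\bu,\by')$ containing $1$. Let $\Delta\in E[\bu,\by']$ be a common denominator for the matrices of multiplication by the members of $\by$. Elements of $\Delta^eV(h,e)$ have coordinates of degree $O(h)$ in $\bu$ and $O(e)$ in $\by'$. The polynomials of degree $O(h)$ in $\bu$ span a space of dimension $O(h)$, which gives the bound.

(2) For $0\leq a<\lambda$ and $0\leq e_l<b$, consider the products
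\[ \varpi^a\prod_{l<J}\theta_{l+1}^{e_l}\,\theta_l^{\,b-1-e_l}\in V(bJh,bJe). \]
Up to a common constant, their valuations are $a+\lambda(b-1)\sum e_lb^l$. These are distinct, so the $\lambda b^J$ products are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
Write $\alpha_i=a_i/d_i$ with $a_i,d_i\in\Kb[\bw]$. Replace $\pi$ by $\pi^{b^n}$ for a large $n$. We may then assume that the series $a_i$, $d_i$, $\alpha_i$ and $g_i(x_i,z)$ converge at $\pi$, and that no $a_i$ or $d_i$ vanishes at any $\pi^{b^l}$. Let $v$ be the valuation of $\CC$ with $v(\pi)=1$.

Let $\bu$ be the tuple consisting of the elements of $\FF_b$, the values $\bw(\pi)$, the coefficients of the $a_i$ and $d_i$ as polynomials in $\bw$, and the inverse of the first nonzero Taylor coefficient of each $d_i$. An element of $\Kb$ has \emph{size} at most $h$ if it is a polynomial of degree at most $h$ in $\bu$ over $\FF_p$. By the product formula, a nonzero element of size at most $h$ has $|v|=O(h)$.

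Let $N$ be a large integer. Implied constants will not depend on $N$. Call $B(z,Y_1,\ldots,Y_m)$ \emph{admissible} if it has degree less than $N$ in each variable, and write
\[ \Lambda(z)=B(z,g_1,\ldots,g_m)=\sum_j c_jz^j . \]
We will use two facts repeatedly.

\smallskip
(a) If $B$ is an admissible monomial, then $c_j$ is a polynomial in $X$ whose coefficients have size $O(j)$. Its total degree is at most $j$, and its degree in each $X_i$ is at most $N\log_2(j+1)$. This holds because the $j$-th Taylor coefficient of $\alpha_i$ has size $O(j)$, and the $n$-th term of $g_i$ has order at least $2^n-1$.

\smallskip
(b) Put $\Delta_n=\prod_i\prod_{l<n}a_i(z^{b^l})^N$. For admissible $B$ and $l\leq n$, the series $\Delta_n(z)\Lambda(z^{b^l})$ is a polynomial of degree $O(Nb^n)$ in $\bw$, of degree $O(N)$ in the $g_i(X_i,z)$, and of degree $O(nN)$ in the $1/X_i$. Its coefficients are linear combinations of those of $B$, with multipliers of size $O(nN)$. This follows by iterating $g_i(X_i,z^b)=(g_i(X_i,z)-1)/(X_i\alpha_i(z))$.

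\smallskip
\emph{Step 1: a zero estimate, uniform on $\cU$.} Let $X\in\cU$, and let $B\neq0$ be admissible with coefficients in $\Kb$. Then $\Lambda\neq0$. We claim that its order $\nu$ is less than $\nu_1:=N^{m+2}$.

Suppose $\nu\geq2$, and put $J=\lceil\log_b\nu\rceil$. Apply Lemma~\ref{count}(2) to the series $\theta_l=\Delta_J(z)\Lambda(z^{b^l})$, with the field $\Kb$, the tuples $\bw$ and $(g_i)$, the valuation $\ord_z$, and $\lambda=\nu$. By (b) we may take $h=O(Nb^J)$ and $e=O(N)$. Counting monomials in the $g_i$ bounds the dimension from above, uniformly in $X$. We get $\nu b^J\ll JNb^J(JN)^m$. So $\nu\ll(N\log\nu)^{m+1}$, and the claim follows for large $N$.

\smallskip
\emph{Step 2: an estimate at $X=x$.} Let $\mathcal M(X)$ be the matrix of the linear map $B\mapsto(c_j)_{j<\nu_1}$. By Step 1, its maximal minors have no common zero in $\cU$. By (a), they have degree $N^{O(1)}$ and coefficients of size $N^{O(1)}$. The set $\cU$ is defined by linear equations and one inequation $\Theta(X)\neq0$, all over $\FF_p$. Adjoin to the minors these linear equations and $1-X_0\Theta(X)$.

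Koll\'ar's Nullstellensatz \cite{Ko} says that if polynomials $F_i$ of degree at most $D\geq3$ in $m+1$ variables have no common zero over an algebraically closed field, then $1=\sum A_iF_i$ with $\deg A_iF_i\leq D^{m+1}$. In our case this is a solvable system of $N^{O(1)}$ linear equations for the coefficients of the $A_i$. By Cramer's rule, it has a solution whose entries are quotients of elements of size $N^{O(1)}$. Substituting $X=x$ and $X_0=1/\Theta(x)$, we find a maximal minor of $\mathcal M(x)$ with valuation at most $N^{O(1)}$.

Now let $B\neq0$ be admissible over $\CC$, let $v(B)$ be the least valuation of a coefficient, and take $X=x$. Cramer's rule and (a) give
\[ \min_{j<\nu_1}v(c_j)\leq v(B)+N^{O(1)},\qquad v(c_j)\geq v(B)-O(j)\quad\text{for all } j . \]
Hence there is a constant $C$ such that, for $t\geq N^C$,
\begin{equation}\label{head}
\min_{j<\nu_1}\big(v(c_j)+jt\big)<\min_{j\geq\nu_1}\big(v(c_j)+jt\big).
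\end{equation}

\smallskip
\emph{Step 3: an auxiliary function.} Put $\nu_0=\lfloor(N/2)^{m+1}\rfloor$ and $D=\lceil N\log_2N^{m+1}\rceil$. We seek a nonzero admissible $B^*(X;z,Y)$, whose coefficients are polynomials of degree less than $D$ in each $X_i$, such that
\[ B^*\big(X;z,g_1(X_1,z),\ldots,g_m(X_m,z)\big)\equiv0\bmod z^{\nu_0}\quad\text{identically in } X . \]
There are $D^mN^{m+1}$ unknowns. By (a) there are at most $\nu_0(2D)^m$ equations, which is fewer. Cramer's rule gives a solution with entries of size $N^{O(1)}$.

Expand $B^*(x+\epsilon;z,Y)$ in the variables $\epsilon_1,\ldots,\epsilon_m$, and let $B(z,Y)$ be a nonzero coefficient of a monomial of least total degree. Taking the coefficient of that monomial in the congruence shows that $\Lambda=B(z,g(x,z))$ vanishes to order at least $\nu_0$. The coefficients of $B$ are polynomials in $x$ of degree $O(N\log N)$, with coefficients of size $N^{O(1)}$.

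\smallskip
\emph{Step 4: a range in which one term dominates.} From now on, use Lemma~\ref{count} with $E=\FF_p$, the tuple $\bu$, and
\[ \by=\big(x_i,\ 1/x_i,\ g_i(x_i,\pi)\big)_{1\leq i\leq m}. \]
Then $r$ is the transcendence degree which we must bound. The $c_j$ with $j<\nu_1$ lie in $V(N',N')$, with $N'=N^{O(1)}$.

Let $\mathcal D$ be the set of positive differences $v(c_j)-v(c_{j'})$, for nonzero $c_j,c_{j'}$ with $j,j'<\nu_1$. Suppose $\mathcal D$ contains $\ell$ numbers, each more than twice the one before. Choosing one factor from each of the $\ell$ corresponding pairs gives $2^\ell$ products with distinct valuations in $V(\ell N',\ell N')$. So $2^\ell\ll(\ell N')^{r+1}$, and $\ell=O(\log N)$.

Put $J=\lceil\log_b\nu_1\rceil$. Choose $n_1=O(\log N)$ so that $b^{n_1}$ exceeds both $N^C$ and the sizes in Step 3. Consider the intervals $[b^n,b^{n+2J}]$ with $n=n_1+i(2J+2)$, for $i=0,1,\ldots$. Only $O(\log N)$ of them meet $\mathcal D$. So we can fix such an $n=O(\log^2N)$ for which the interval misses $\mathcal D$.

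For $b^n\leq t\leq b^{n+J}$, no two of the finite numbers $v(c_j)+jt$ with $j<\nu_1$ are equal, since an equality would put $|j-j'|t$ in $\mathcal D$. Together with \eqref{head}, this shows that a single index $\nu$, with $\nu_0\leq\nu<\nu_1$, gives the strict minimum throughout this range. Therefore
\[ v\big(\Lambda(\pi^{b^{n+l}})\big)=v(c_\nu)+\nu b^{n+l}\qquad(0\leq l\leq J). \]

\smallskip
\emph{Step 5: conclusion.} Put $\theta_l=\Delta_{n+J}(\pi)\Lambda(\pi^{b^{n+l}})$. By (b), these lie in $V(h,e)$, where we may take $h$ to be a constant multiple of $Nb^{n+J}$ and $e=O(N\log^2N)$. Both parts of Lemma~\ref{count} apply, with $\lambda=\nu b^n\leq b^{n+J}$. They give
\[ \nu b^{n+J}\ll Jh(Je)^r\ll b^{n+J}N^{r+1}(\log N)^{3r+1}. \]
Since $\nu\geq\nu_0\gg N^{m+1}$ and $N$ is arbitrarily large, we conclude that $r\geq m$.
\end{proof}

\section{Proof of independence}

We can now prove Theorem~\ref{main}. Choose $Q$ divisible by $\delta$ and by a power of $p$ exceeding every $j_i$, and such that all roots of all the $1-\psi_i(\infty)x^\delta$ satisfy $x^Q=1$. Let $Q_p$ be the largest power of $p$ dividing $Q$. For $X\neq0$, the sequences
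\[ \gamma_d=\binom{d}{j}x^d\qquad(x^Q=X,\quad 0\leq j<Q_p) \]
form a basis for the solutions of $\gamma_{d+Q}=X\gamma_d$, and for them
\[ \sum_{d\geq0}\gamma_dS_d=x^j\,\partial^jL(\psi,x). \]
The solutions of $\gamma_d=\psi(\infty)\gamma_{d+\delta}$ are spanned by the sequences of this form for which $(\psi,x,j)$ is Eulerian. All of those have $X=1$.

Group the given triples according to the pair $(\psi,X)$, where $X=x^Q$. When $X\neq1$, enlarge the group to all $Q$ triples $(\psi,x,j)$ with $x^Q=X$ and $j<Q_p$. Each added triple raises the transcendence degree by at most one, so it is enough to prove the theorem for the enlarged list.

To a group with $X=1$, attach the vectors $\gamma_d=\binom dj x^d$ of its triples. To a group with $X\neq1$, attach the standard basis of $\Kb^Q$. In either case, the sums $\sum\gamma_dS_d$ and the values $\partial^jL(\psi,x)$ of the group determine one another over the algebraic closure of $K(X)$.

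Now replace the numbers $X$ by any elements of $\Kb^\times$ having the same coincidences with each other and with $1$. The groups become distinct blocks. By Proposition~\ref{euler}, the only combinations of our vectors that can telescope are the multiples of the vector of the one permitted Eulerian triple. So Proposition~\ref{func} applies, and the $U_\gamma$ are algebraically independent over $F$. In particular each $\beta_\gamma$ is nonzero.

Put $\alpha_\gamma=\Psi_{[Q]}\,\varphi\beta_\gamma/\beta_\gamma$, which does not depend on $X$. Then
\[ U_\gamma/\beta_\gamma=\sum_{n\geq0}X^n\,\alpha_\gamma(z)\alpha_\gamma(z^b)\cdots\alpha_\gamma(z^{b^{n-1}}). \]
Since $\Psi_{[Q]}\,\varphi\Psi_{[d]}=\Psi_{[d]}\,\sigma^d\Psi_{[Q]}$, Corollary~\ref{entire} gives
\[ \ord_z\alpha_\gamma\geq\min_{0\leq d<Q}\big(\ord_z\Psi_{[Q]}+(b-1)\ord_z\Psi_{[d]}\big)=\min_{0\leq d<Q}\ord_z\sigma^d\Psi_{[Q]}>0 . \]
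So the series $U_\gamma/\beta_\gamma$ satisfy the hypotheses of Theorem~\ref{crit}, with the original numbers $X$ as parameters. By \eqref{tail}, their values at $\pi^{b^n}$, for large $n$, generate the same field as the sums $\sum\gamma_dS_d$ over the field generated by $\Kb$ and the numbers $X$. Theorem~\ref{crit} shows that this field has transcendence degree at least the number of triples. This proves Theorem~\ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{An} G. Anderson, An elementary approach to $L$-functions mod $p$, J. Number Theory 80 (2000).
\bibitem{AT} G. Anderson and D. Thakur, Tensor powers of the Carlitz module and zeta values, Ann. of Math. 132 (1990).
\bibitem{Bo} G. B\"ockle, The distribution of the zeros of the Goss zeta-function for $A=\FF_2[x,y]/(y^2+y+x^3+x+1)$, Math. Z. 275 (2013).
\bibitem{BP} G. B\"ockle and R. Pink, \emph{Cohomological theory of crystals over function fields}, EMS, 2009.
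\bibitem{Ca} L. Carlitz, On certain functions connected with polynomials in a Galois field, Duke Math. J. 1 (1935).
\bibitem{CY} C.-Y. Chang and J. Yu, Determination of algebraic relations among special zeta values in positive characteristic, Adv. Math. 216 (2007).
\bibitem{Dem} F. Demeslay, \emph{Formules de classes en caract\'eristique positive}, thesis, Caen, 2015.
\bibitem{Den} L. Denis, Ind\'ependance alg\'ebrique de logarithmes en caract\'eristique $p$, Bull. Austral. Math. Soc. 74 (2006).
\bibitem{Fe} G. Fernandes, M\'ethode de Mahler en caract\'eristique non nulle: un analogue du th\'eor\`eme de Ku. Nishioka, arXiv:1707.08033.
\bibitem{Go1} D. Goss, \emph{Basic structures of function field arithmetic}, Springer, 1996.
\bibitem{Go2} D. Goss, A Riemann hypothesis for characteristic $p$ $L$-functions, J. Number Theory 82 (2000).
\bibitem{GN} N. Green and T. Ngo Dac, Algebraic relations among Goss's zeta values on elliptic curves, Forum Math. Sigma 11 (2023).
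\bibitem{GP} N. Green and M. Papanikolas, Special $L$-values and shtuka functions for Drinfeld modules on elliptic curves, arXiv:1607.04211.
\bibitem{Ko} J. Koll\'ar, Sharp effective Nullstellensatz, J. Amer. Math. Soc. 1 (1988).
\bibitem{KU} J. Kramer-Miller and J. Upton, Zeros of the Goss zeta function, arXiv:2312.01264.
\bibitem{Ku} K. Kubota, On the algebraic independence of holomorphic solutions of certain functional equations and their values, Math. Ann. 227 (1977).
\bibitem{LP} B. Lutes and M. Papanikolas, Algebraic independence of values of Goss $L$-functions at $s=1$, J. Number Theory 133 (2013).
\bibitem{Ni} K. Nishioka, \emph{Mahler functions and transcendence}, Lecture Notes in Math. 1631, Springer, 1996.
\bibitem{Ph} P. Philippon, Crit\`eres pour l'ind\'ependance alg\'ebrique, Publ. Math. IH\'ES 64 (1986).
\bibitem{Sh} J. Sheats, The Riemann hypothesis for the Goss zeta function for $\FF_q[T]$, J. Number Theory 71 (1998).
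\bibitem{Sp} D. Speyer, Some sums over irreducible polynomials, Algebra Number Theory 11 (2017).
\bibitem{Th1} D. Thakur, Surprising symmetries in distribution of prime polynomials, arXiv:1512.02685.
\bibitem{Th2} D. Thakur, Shtukas and Jacobi sums, Invent. Math. 111 (1993).
\bibitem{Wan} D. Wan, On the Riemann hypothesis for the characteristic $p$ zeta function, J. Number Theory 58 (1996).
\bibitem{Ye} J. Ye, On the transcendence of twisted special $L$-values at non-negative integers in characteristic $p$, arXiv:2607.26416.
\bibitem{Yu} J. Yu, Transcendence and special zeta values in characteristic $p$, Ann. of Math. 134 (1991).
\end{thebibliography}

\end{document}
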